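\documentclass[12pt,reqno]{amsproc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{problem}{Problem}
\numberwithin{equation}{section}

\def\M{\mathcal M}
\def\N{\mathcal N}
\def\R{\mathcal R}
\def\D{\mathcal D}
\def\K{\mathcal K}
\def\B{\mathcal B}
\def\C{\mathcal C}
\def\bM{\mathbf M}
\def\bN{\mathbf N}
\def\bD{\mathbf D}
\def\bH{\mathbf H}
\def\bT{\mathbf T}
\def\ZZ{\mathbb Z}
\def\CC{\mathbb C}
\def\op{\mathrm{op}}
\def\std{\mathrm{std}}
\def\Ind{\operatorname{Ind}}
\def\Tr{\operatorname{Tr}}
\def\Re{\operatorname{Re}}

\begin{document}

\title[Norm ultrapowers of type ${\rm II}_1$ factors]{Norm ultrapowers of type ${\rm II}_1$ factors remember hyperfiniteness}
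\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Shen and Shi showed that Halmos' eighth problem has a negative answer in non-$\Gamma$ type ${\rm II}_1$ factors. Thus operator norm approximation, which is recorded by the $C^*$-algebra $\ell^\infty(\M)/c_0(\M)$, sees some of the structure of a factor $\M$.

We prove in Theorem \ref{main} that it sees all of the hyperfinite type ${\rm II}_1$ factor $\R$. A factor with separable predual is isomorphic to $\R$ as soon as it has the same algebra $\ell^\infty/c_0$, the same norm ultrapower, or the same first-order theory as a $C^*$-algebra. By contrast, continuum many such factors share the tracial theory of $\R$. The result follows from Theorem \ref{min}, by which every $*$-isomorphism between norm ultraproducts of type ${\rm II}_1$ factors preserves minimal tensor norms computed coordinate by coordinate. We also deduce, in Theorem \ref{exact}, that norm ultrapowers remember weak exactness.
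\end{abstract}

\maketitle

\section{Introduction}

An operator in a factor $\M$ is \emph{reducible} if it commutes with a projection of $\M$ other than $0$ and $I$. Halmos' eighth problem \cite{Hal} asked whether such operators are norm dense in $\B(\mathcal H)$, and Voiculescu \cite{Voi} proved that they are. Hadwin, Ma and Shen \cite{HMS} extended this to all properly infinite factors with separable predual. In the opposite direction, Shen and Shi \cite{SS} proved that reducible operators are nowhere dense in every type ${\rm II}_1$ factor without property $\Gamma$.

These results use the operator norm to tell factors apart. As explained in Section 5 of \cite{SS}, the closure of the reducible operators is described by relative commutants in $\ell^\infty(\M)/c_0(\M)$. One may equally use a \emph{norm ultrapower} $\prod_\omega\M$, the quotient of $\ell^\infty(\M)$ by the sequences with $\lim_\omega\|x_n\|=0$. Indeed, reducible operators are dense in $\M$ exactly when each element of $\prod_\omega\M$ commutes with a nontrivial projection. Halmos' problem is therefore one instance of a general question.

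\begin{problem}
How much of a type ${\rm II}_1$ factor $\M$ is determined by $\ell^\infty(\M)/c_0(\M)$, or by $\prod_\omega\M$?
\end{problem}

For the trace norm, the corresponding question has a discouraging answer. By Farah, Hart and Sherman \cite[Theorem 4.3]{FHS}, every type ${\rm II}_1$ factor has the same tracial first-order theory as continuum many non-isomorphic factors with separable predual. In particular, tracial ultrapowers cannot recognize the hyperfinite factor $\R$. Recent work has found more that they do recognize \cite{AG,GJKP,Pet}, and has clarified the behaviour of type ${\rm II}_1$ factors as $C^*$-algebras \cite{HW,Oz26}. As far as we know, however, no type ${\rm II}_1$ factor was known to be determined by its norm ultrapower.

Our main result answers the problem completely for $\R$.

\medskip
\noindent\textsc{Theorem} \ref{main}. \emph{For a factor $\M$ with separable predual, the following statements are equivalent:
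\begin{enumerate}[label={\rm(\roman*)}]
\item $\M\cong\R$.
\item $\ell^\infty(\M)/c_0(\M)\cong\ell^\infty(\R)/c_0(\R)$.
\item A norm ultrapower of $\M$ is isomorphic to a norm ultrapower of $\R$.
\item $\M$ and $\R$ are elementarily equivalent as $C^*$-algebras.
\end{enumerate}
For an arbitrary factor $\M$, each of {\rm(ii)--(iv)} implies that $\M$ is injective and of type ${\rm II}_1$.}
\medskip

No set-theoretic hypothesis is used. The proof takes three steps, and a fourth gives an application to non-injective factors. For $a_1,b_1,\ldots,a_k,b_k$ in $\M$, we compare the norms of the map $\xi\mapsto\sum_i a_i\xi b_i$ on two Hilbert spaces: $L^2(\M)$, and the Hilbert--Schmidt operators on $L^2(\M)$. We call them the \emph{standard} and the \emph{minimal} norm. They agree for all choices exactly when $\M$ is injective.

\medskip
\noindent\textbf{Step One.} The operator norm does not neglect projections of small trace, and this is what drives \cite{SS}. In Proposition \ref{std} we use such projections to recover the standard norm from a norm ultraproduct.

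\medskip
\noindent\textbf{Step Two.} The main difficulty is to recognize a matrix algebra, of unknown size, from boundedly many approximate relations. We generate the algebra by a representation of the Kazhdan group $G=\ZZ^3\rtimes\mathrm{SL}_3(\ZZ)$, obtained from a fixed $7$-dimensional one by repeated induction. The whole chain of inductions is expressed by a single unitary equivalence, and we call a representation satisfying it \emph{anchored}.

\medskip
\noindent\textsc{Proposition} \ref{anchor}. \emph{An anchored representation of $G$ in a norm ultraproduct of type ${\rm II}_1$ factors has a nonzero central vector in the ultraproduct of the Hilbert--Schmidt spaces.}
\medskip

The idea of playing a comparison of Kazhdan projections against finiteness is borrowed from the recent constructions of infinite $C^*$-algebras out of finite ones; see Ozawa \cite{Oz26}. The use of finite-dimensional representations of Kazhdan groups goes back to Wassermann \cite{Was}. Spectral gap is used to control matrix subalgebras in tracial formulas in \cite{AG,GJKP,Bic}.

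\medskip
\noindent\textbf{Step Three.} By excision, the minimal norm is almost attained on a matrix algebra in a small corner. Together with the first two steps, this gives a theorem about all type ${\rm II}_1$ factors, from which Theorem \ref{main} follows.

\medskip
\noindent\textsc{Theorem} \ref{min}. \emph{Every $*$-isomorphism between norm ultraproducts of type ${\rm II}_1$ factors preserves the limit of the minimal norms.}

\medskip
\noindent\textbf{Step Four.} From Theorem \ref{min} we obtain a second invariant.

\medskip
\noindent\textsc{Theorem} \ref{exact}. \emph{If two type ${\rm II}_1$ factors have isomorphic norm ultrapowers and one of them is weakly exact, then so is the other.}
\medskip

Consequently, for every weakly exact type ${\rm II}_1$ factor, such as a free group factor, the norm ultrapower is a strictly finer invariant than the tracial one (Corollary \ref{finer}).

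Two questions are not settled here. We do not determine which factors with property $\Gamma$ have a dense set of reducible operators, a matter raised in \cite{SS}. Nor do we know whether any non-injective type ${\rm II}_1$ factor is determined by its norm ultrapower.

Section 2 fixes notation and lists the known results we use. Sections 3, 4, 5 and 6 carry out the four steps in order.

\section{Preliminaries and Notation}

We write $\tau$ for the trace of a type ${\rm II}_1$ factor and $M_d$ for the $d\times d$ matrices, and we abbreviate ``unital completely positive'' to ``u.c.p.'' Ultrafilters may live on any index set, but are assumed to be countably incomplete, as are free ultrafilters on $\mathbb N$. So we may fix numbers $\delta_n>0$ with $\lim_\omega\delta_n=0$.

Throughout,
\[
\bM=\prod\nolimits_\omega\M_n
\]
is a norm ultraproduct of type ${\rm II}_1$ factors, and $\bN$ is another one, possibly along a different ultrafilter. Projections and unitaries of $\bM$ lift to projections and unitaries, and every element lifts without increasing its norm. A norm ultraproduct of finite von Neumann algebras is stably finite, since in a finite von Neumann algebra left invertible elements are invertible.

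Let $\M$ be a type ${\rm II}_1$ factor. An element $Z=\sum_i a_i\otimes b_i$ of the algebraic tensor product $\M\odot\M^\op$ acts by
\[
Z\xi=\sum\nolimits_i a_i\xi b_i
\]
on $L^2(\M)$, and by the same formula on the Hilbert--Schmidt class $S_2(L^2(\M))$. The two operator norms are denoted by $\|Z\|_\std$ and $\|Z\|_{\min}$. The second is the norm of $\M\otimes_{\min}\M^\op$. We use the following results.

\begin{enumerate}[label={\rm(\Alph*)}]
\item\label{A} We have $\|Z\|_{\min}\le\|Z\|_\std$, because $\|\cdot\|_\std$ is a $C^*$-norm when $\M$ is a factor. Equality holds for all $Z$ if and only if $\M$ is injective. An injective type ${\rm II}_1$ factor with separable predual is isomorphic to $\R$. See \cite{EL,Con}.
\item\label{B} For a finite set $F\subseteq\M$ and $\delta>0$, there is a nonzero projection $q$ with $\|qyq-\tau(y)q\|<\delta$ for $y\in F$. Indeed, $\tau$ is a weak$^*$ limit of pure states by Glimm's lemma. So excision \cite{AAP} gives $h\ge0$ of norm one with $\|h(y-\tau(y))h\|<\delta/4$, and we take $q=1_{[1/2,1]}(h)$.
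\item\label{C} The group $G=\ZZ^3\rtimes\mathrm{SL}_3(\ZZ)$ has property (T) \cite{BHV}. Hence $C^*(G)$ contains a projection, the \emph{Kazhdan projection}, which acts in each unitary representation as the projection onto the invariant vectors \cite{AW}.
\item\label{D} A u.c.p.\ map $\psi$ from a unital $C^*$-algebra $B$ into $\M^\op$ is a point-ultraweak limit of maps $\beta\alpha$, with $\alpha:B\to M_l$ and $\beta:M_l\to\M^\op$ u.c.p., if and only if the map $x\otimes y\mapsto x\otimes\psi(y)$ from $\M\odot B$ into $\B(L^2(\M))$ is continuous for the minimal norm \cite[Theorem 3.8.5]{BO}.
\end{enumerate}

Let $\bH_\std$ and $\bH_{\min}$ be the Hilbert space ultraproducts of the spaces $L^2(\M_n)$ and $S_2(L^2(\M_n))$. The algebra $\bM\odot\bM^\op$ acts on both. If $Z_n$ is obtained by lifting the coefficients of $Z$, the two norms of $Z$ are
\[
|Z|_\std=\lim\nolimits_\omega\|Z_n\|_\std
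\quad\text{and}\quad
|Z|_{\min}=\lim\nolimits_\omega\|Z_n\|_{\min}.
\]
The reader should not confuse $|\cdot|_{\min}$ with the norm of $\bM\otimes_{\min}\bM^\op$, which any isomorphism preserves trivially.

Let $\C_\std(\bM)$ and $\C_{\min}(\bM)$ be the $C^*$-algebras generated by the two actions. By \ref{A}, the second is canonically a quotient of the first. It is contained in the stably finite $C^*$-algebra
\[
\bT=\prod\nolimits_\omega(\M_n\,\overline\otimes\,\M_n^\op),
\]
which acts faithfully on $\bH_{\min}$. For a $*$-isomorphism $\Phi:\bM\to\bN$, we also write $\Phi$ for the induced maps on matrices and on algebraic tensor products.

The next two lemmas are standard.

\begin{lemma}\label{trace}
Let $e=(e_n)$ be a nonzero projection in $\bM$. Then
\[
\tau_e(x)=\lim\nolimits_\omega\tau(x_n)/\tau(e_n),\qquad x_n\in e_n\M_ne_n,
\]
is the only tracial state on $e\bM e$.
\end{lemma}

\begin{proof}
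Let $h$ be a self-adjoint contraction in a type ${\rm II}_1$ factor and let $m\ge1$. Choose projections $p_1,\ldots,p_m$ of trace $1/m$ with sum $I$, commuting with $h$, and numbers $-1\le t_0\le\cdots\le t_m\le1$ with $t_{j-1}p_j\le hp_j\le t_jp_j$. If a unitary $u$ permutes the $p_j$ cyclically, then
\[
\Big\|\frac1m\sum\nolimits_{j=1}^m u^jhu^{-j}-\tau(h)I\Big\|\le\frac2m.
\]
Applying this in each $e_n\M_ne_n$ shows that every tracial state agrees with $\tau_e$ up to $2/m$ on self-adjoint contractions.
\end{proof}

\begin{lemma}\label{corona}
If $\M$ and $\N$ are factors and $\ell^\infty(\M)/c_0(\M)\cong\ell^\infty(\N)/c_0(\N)$, then $\M$ and $\N$ have isomorphic norm ultrapowers.
\end{lemma}

\begin{proof}
By Dixmier's averaging theorem, $\operatorname{dist}(x,\CC I)\le\sup_{\|y\|\le1}\|[x,y]\|$ in any factor. So both algebras have center $\ell^\infty/c_0$, whose characters are the free ultrafilters on $\mathbb N$. The quotient by the closed ideal generated by the kernel of such a character is the corresponding norm ultrapower. An isomorphism matches these ideals.
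\end{proof}

\section{The standard norm in a norm ultraproduct}

In this section we describe $|\cdot|_\std$ in terms of the $C^*$-algebra $\bM$ alone. A unit vector of $L^2(\M_n)$ may have singular values of very different sizes, and no rescaling of it need be visible in $\bM$. The following lemma, in the spirit of Connes' spectral cut-off arguments \cite{Con}, removes this difficulty.

\begin{definition}
Let $\mathcal A$ be a von Neumann algebra with a faithful normal semifinite trace, and let $c>0$. A nonzero element $\xi\in\mathcal A$ is \emph{$c$-flat} if the support $s$ of $|\xi|$ has finite trace and $cs\le|\xi|\le s$.
\end{definition}

\begin{lemma}\label{flat}
For each $\varepsilon>0$ there is a constant $c=c(\varepsilon)>0$ with the following property. Let $\mathcal A$ be as above, and let $Z\xi=\sum_i a_i\xi b_i$, where $a_i,b_i\in\mathcal A$ and $\sum_i\|a_i\|\|b_i\|\le1$. For each nonzero $\eta\in L^2(\mathcal A)$ there is a spectral projection $f$ of $|\eta|$ such that a scalar multiple $\xi$ of $\eta f$ is $c$-flat and
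\[
\frac{\|Z\xi\|_2}{\|\xi\|_2}\ge\frac{\|Z\eta\|_2}{\|\eta\|_2}-\varepsilon.
\]
\end{lemma}

\begin{proof}
Assume $\|\eta\|_2=1$, and fix an integer $r\ge2$ with $4/(r-1)\le\varepsilon^2$. The map $Y=Z^*Z$ is a contraction on both $L^1(\mathcal A)$ and $L^2(\mathcal A)$. For $j\in\ZZ$, put
\[
\eta_j=\eta\,1_{(r^{-j-1},\,r^{-j}]}(|\eta|).
\]
Then
\[
|\langle Y\eta_j,\eta_l\rangle|\le\|\eta_j\|_1\|\eta_l\|\le r^{j+1-l}\|\eta_j\|_2^2.
\]
Summing over $l\ge j+2$ and using $Y=Y^*$, we see that the pairs with $|j-l|\ge2$ contribute at most $2/(r-1)$ to $\langle Y\eta,\eta\rangle$ in absolute value. Also, for some residue $s$ modulo $r$,
\[
\sum_{j\equiv s}2|\langle Y\eta_j,\eta_{j+1}\rangle|\le\sum_{j\equiv s}\big(\|\eta_j\|_2^2+\|\eta_{j+1}\|_2^2\big)\le\frac2r.
\]
Let $\xi_t$ be the sum of the $\eta_j$ with $s+tr<j\le s+(t+1)r$. Then $\sum_t\|\xi_t\|_2^2=1$ and $\sum_t\|Z\xi_t\|_2^2\ge\|Z\eta\|_2^2-\varepsilon^2$. Hence some nonzero $\xi_t$ satisfies
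\[
\|Z\xi_t\|_2^2\ge\big(\|Z\eta\|_2^2-\varepsilon^2\big)\|\xi_t\|_2^2.
\]
A multiple of $\xi_t$ is $r^{-r}$-flat.
\end{proof}

\begin{proposition}\label{std}
If $\Phi:\bM\to\bN$ is a $*$-isomorphism, then $|\Phi(Z)|_\std=|Z|_\std$ for every $Z\in\bM\odot\bM^\op$. Hence $\Phi$ induces a $*$-isomorphism from $\C_\std(\bM)$ onto $\C_\std(\bN)$.
\end{proposition}

\begin{proof}
Let $Z=\sum_{i=1}^ka_i\otimes b_i$ with $\sum_i\|a_i\|\|b_i\|\le1$. For $x\in\bM$, write $Zx=\sum_i a_ixb_i\in\bM$. By Lemma \ref{trace}, it is enough to prove that
\begin{equation}\label{formula}
|Z|_\std^2=\sup\frac{\tau_e\big(e(Zx)^*(Zx)e\big)}{\tau_e(x^*x)},
\end{equation}
where $e$ runs over the nonzero projections of $\bM$ and $x\in\bM e$ satisfies $\tau_e(x^*x)>0$.

Lifting $x$ to $x_n\in\M_ne_n$, the quotient in \eqref{formula} becomes
\[
\lim\nolimits_\omega\|(Z_nx_n)e_n\|_2^2\big/\|x_n\|_2^2,
\]
which is at most $|Z|_\std^2$.

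Conversely, fix $\varepsilon>0$. Lemma \ref{flat} provides $c$-flat elements $x_n\in\M_n$, with $c$ independent of $n$, such that $\|Z_nx_n\|_2\ge(\|Z_n\|_\std-2\varepsilon)\|x_n\|_2$. Let $s_n$ be the right support of $x_n$. Let $e_n$ be the join of $s_n$ and the right supports of $x_nb_{1,n},\ldots,x_nb_{k,n}$. Then $(Z_nx_n)e_n=Z_nx_n$ and $\tau(e_n)\le(k+1)\tau(s_n)$. Thus $x=(x_n)$ and $e=(e_n)$ satisfy $\tau_e(x^*x)\ge c^2/(k+1)>0$, and the square root of their quotient in \eqref{formula} is at least $|Z|_\std-2\varepsilon$.
\end{proof}

\section{Anchored representations of a Kazhdan group}

The goal of this section is Proposition \ref{anchor}, which produces Hilbert--Schmidt vectors from a purely algebraic relation in $\bM$.

A \emph{representation of $G$ over} a unital $C^*$-algebra $A$ is a homomorphism from $G$ into the unitary group of $pM_k(A)p$, for some $k$ and some projection $p\in M_k(A)$. Direct sums are formed as usual. We write $\alpha\simeq\beta$ if there is a rectangular matrix $v$ over $A$ with $v^*v=\beta(1)$ and $\alpha(g)=v\beta(g)v^*$ for all $g$. A finite-dimensional unitary representation $\pi$ and a projection $q\in A$ give a representation $\pi\otimes q$ over $A$.

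The subgroup $H=2\ZZ^3\rtimes\mathrm{SL}_3(\ZZ)$ has index $8$ in $G$, and $\iota(2v,g)=(v,g)$ is an isomorphism from $H$ onto $G$. For a representation $\alpha$ over $A$, let $\Ind\alpha$ be the representation of $G$ induced from $\alpha\circ\iota$. Explicitly, fix representatives $\dot t$ of the cosets $t\in G/H$. Then
\begin{equation}\label{ind}
(\Ind\alpha)(g)=\sum_{t\in G/H}E_{gt,t}\otimes\alpha\big(\iota(\dot s^{-1}g\dot t)\big),\qquad s=gt,
\end{equation}
where the $E_{s,t}$ are the matrix units of $M_8$. This operation commutes with $*$-homomorphisms of $A$ and respects direct sums and equivalence.

Let $O_m$ be the set of characters of $\ZZ^3$ of order exactly $2^m$. It has
\[
d_m=7\cdot8^{m-1}
\]
elements. Let $\pi_1$ be the representation of $G$ on $\ell^2(O_1)$ in which $\ZZ^3$ acts diagonally through these characters and $\mathrm{SL}_3(\ZZ)$ permutes them. Put $\pi_{m+1}=\Ind\pi_m$.

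\begin{lemma}\label{irr}
Each $\pi_m$ is irreducible of dimension $d_m$.
\end{lemma}

\begin{proof}
We claim that $\pi_m|_{\ZZ^3}$ is the direct sum of the characters in $O_m$, each occurring once. Suppose this holds for $m$. Since $G=\ZZ^3H$, the restriction of $\pi_{m+1}$ to $\ZZ^3$ is induced from $2\ZZ^3$. It is therefore the sum of the characters $\chi$ with $\chi^2\in O_m$, and these form $O_{m+1}$. This proves the claim.

Now identify $O_m$ with the vectors in $(\ZZ/2^m\ZZ)^3$ having an odd coordinate. Elementary row operations carry each of them to $(1,0,0)$, so $\mathrm{SL}_3(\ZZ)$ is transitive on $O_m$. An operator commuting with $\pi_m(G)$ is diagonal by the claim, and scalar by transitivity.
\end{proof}

\begin{definition}
A representation $\sigma$ of $G$ over $A$ is \emph{anchored} if there are a representation $\rho$ over $A$ and a nonzero projection $q\in A$ such that
\begin{equation}\label{anch}
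\Ind\rho\oplus(\pi_1\otimes q)\simeq\rho\oplus\sigma.
\end{equation}
\end{definition}

Clearly $*$-isomorphisms preserve this property.

Let $\sigma$ be a representation of $G$ by unitaries of a corner $e\bM e$. The map $g\mapsto\sigma(g)\otimes\sigma(g)^*$ extends to a $*$-homomorphism $C^*(G)\to\C_\std(\bM)$. We denote the image of the Kazhdan projection by $P_\sigma$. On both $\bH_\std$ and $\bH_{\min}$, it acts as the projection onto the \emph{$\sigma$-central} vectors, that is, those satisfying $\sigma(g)\xi\sigma(g)^*=\xi$ for all $g$.

The next lemma supplies the examples we need. The integers $m_n$ in it are allowed to be unbounded.

\begin{lemma}\label{matrix}
Let $j_n:M_{d_{m_n}}\to\M_n$ be nonzero $*$-homomorphisms with images $\D_n$. Put $\bD=\prod_\omega\D_n$, $e=(j_n(1))$ and $\sigma(g)=(j_n(\pi_{m_n}(g)))$. Then
\begin{enumerate}[label={\rm(\roman*)}]
\item $\sigma$ is anchored;
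\item for $y,z\in\bD$, we have
\[
(y\otimes z)P_\sigma=(yz\otimes e)P_\sigma\quad\text{and}\quad P_\sigma(y\otimes z)P_\sigma=\tau_e(yz)P_\sigma.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i). Fix $n$ and put $m=m_n$, $q_n=j_n(E_{11})$ and $\sigma_n=j_n\circ\pi_m$. Since $d_1+\cdots+d_{m-1}<d_m$, we may define
\[
\rho_n=j_n\circ(\pi_1\oplus\cdots\oplus\pi_{m-1}\oplus0).
\]
Both $\Ind\rho_n\oplus(\pi_1\otimes q_n)$ and $\rho_n\oplus\sigma_n$ are equivalent to $(\pi_1\oplus\cdots\oplus\pi_m)\otimes q_n$. They take values in $M_{15}(\M_n)$ and $M_2(\M_n)$ respectively, so the equivalence between them is given by a $2\times15$ partial isometry over $\M_n$. This size does not depend on $n$, so \eqref{anch} holds over $\bM$. The projection $q=(q_n)$ has norm one.

(ii). The projection $P_\sigma$ is the ultraproduct of the projections onto the $\sigma_n$-central vectors of $L^2(\M_n)$, because the two $*$-homomorphisms of $C^*(G)$ involved agree on $G$. By Lemma \ref{irr}, such a vector $\xi$ commutes with $\D_n$. Thus $y\xi z=yz\xi$ for $y,z\in\D_n$. The functional $y\mapsto\langle y\xi,\xi\rangle$ is then tracial on $\D_n$, so it is $\|\xi\|_2^2$ times the normalized trace. Both identities follow.
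\end{proof}

\begin{proposition}\label{anchor}
Let $\sigma$ be an anchored representation of $G$ by unitaries of a corner $e\bM e$. Then $\bH_{\min}$ contains a nonzero $\sigma$-central vector.
\end{proposition}

\begin{proof}
Let $\alpha$ and $\beta$ be representations over $\bM$, of matrix sizes $k$ and $l$. On the Hilbert space of $k\times l$ matrices over $\bH_{\min}$, consider the operators
\[
\xi\mapsto\alpha(g)\xi\beta(g)^*,\qquad g\in G.
\]
They form a representation of $G$ over $\bT$. By \ref{C}, the projection $p(\alpha,\beta)$ onto their common fixed vectors belongs to $M_{kl}(\bT)$. Write $[\alpha,\beta]$ for its Murray--von Neumann class. This class depends only on the equivalence classes of $\alpha$ and $\beta$, and it is additive in each variable.

We make two observations. First, if $\xi$ is fixed for the pair $(\alpha,\alpha)$, then $1_8\otimes\xi$ is fixed for $(\Ind\alpha,\Ind\alpha)$, by \eqref{ind}. The isometry $V\xi=8^{-1/2}\,1_8\otimes\xi$ is given by a scalar matrix, and $Vp(\alpha,\alpha)V^*\le p(\Ind\alpha,\Ind\alpha)$. Hence
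\[
[\alpha,\alpha]\le[\Ind\alpha,\Ind\alpha].
\]
Second, let $\rho$ and $q$ be as in \eqref{anch}. The space $q\bH_{\min}q$ is nonzero, since $q$ lifts to nonzero projections. For each $\xi$ in it, $1_7\otimes\xi$ is fixed for $(\pi_1\otimes q,\pi_1\otimes q)$. So $t=[\pi_1\otimes q,\pi_1\otimes q]$ is nonzero.

Combining these observations with \eqref{anch} gives
\[
[\rho,\rho]+t\le[\rho\oplus\sigma,\rho\oplus\sigma]=[\rho,\rho]+[\rho,\sigma]+[\sigma,\rho]+[\sigma,\sigma].
\]
Since $\bT$ is stably finite, one of the last three classes is nonzero. Taking adjoints of Hilbert--Schmidt operators if necessary, we obtain a nonzero row $\xi$ over $\bH_{\min}$ that is fixed for $(\sigma,\beta)$, where $\beta$ is $\rho$ or $\sigma$.

Represent $\xi$ by rows $\xi_n=e_n\xi_n$ of Hilbert--Schmidt operators, and put $\eta_n=(\xi_n\xi_n^*)^{1/2}$. Then $\eta=(\eta_n)$ lies in $e\bH_{\min}e$ and has the same norm as $\xi$. Fix $g\in G$ and lift $\sigma(g)+I-e$ to unitaries $u_n$. From $\sigma(g)\xi=\xi\beta(g)$ and $\xi\beta(1)=\xi$ we get
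\[
\lim\nolimits_\omega\|u_n\xi_n\xi_n^*u_n^*-\xi_n\xi_n^*\|_1=0.
\]
By the Powers--St{\o}rmer inequality $\|h^{1/2}-k^{1/2}\|_2^2\le\|h-k\|_1$ for positive trace-class operators, the vector $\eta$ is $\sigma$-central.
\end{proof}

\section{Rigidity of the hyperfinite type ${\rm II}_1$ factor}

We now prove that the minimal norm is preserved. The following consequence of excision places a finite-dimensional compression of $\M$ inside a corner of $\M$.

\begin{lemma}\label{excise}
Let $\M$ be a type ${\rm II}_1$ factor, $F\subseteq\M$ a finite set and $\delta>0$. Let $\K\ne0$ be a finite-dimensional subspace of $L^2(\M)$, and let $\theta:\M\to\B(\K)$ be the compression. Then there are a nonzero $*$-homomorphism $j:\B(\K)\to\M$ and an element $v\in\M$ with
\[
\|v^*av-j(\theta(a))\|<\delta,\qquad a\in F.
\]
\end{lemma}

\begin{proof}
Identify $\B(\K)$ with $M_d$ by an orthonormal basis. Approximating this basis in $L^2(\M)$, we find $\zeta_1,\ldots,\zeta_d\in\M$ such that the matrix $[\tau(\zeta_i^*a\zeta_l)]_{i,l}$ is within $\delta/2$ of $\theta(a)$ for $a\in F$. By \ref{B}, there is a nonzero projection $q$ with
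\[
\big\|[q\zeta_i^*a\zeta_lq]_{i,l}-\theta(a)\otimes q\big\|<\delta,\qquad a\in F.
\]
Passing to a subprojection, we may assume $\tau(q)\le1/d$. Choose a row $w\in M_{1,d}(\M)$ with $w^*w=1_d\otimes q$. Put $j(t)=w(t\otimes q)w^*$ and $v=(\zeta_1q,\ldots,\zeta_dq)w^*$.
\end{proof}

\begin{theorem}\label{min}
Let $\Phi:\bM\to\bN$ be a $*$-isomorphism between norm ultraproducts of type ${\rm II}_1$ factors. Then
\[
|\Phi(Z)|_{\min}=|Z|_{\min},\qquad Z\in\bM\odot\bM^\op.
\]
Hence $\Phi$ induces a $*$-isomorphism from $\C_{\min}(\bM)$ onto $\C_{\min}(\bN)$.
\end{theorem}

\begin{proof}
By symmetry, it suffices to prove that $|\Phi(Z)|_{\min}\ge|Z|_{\min}$. Rescale $Z$ so that its lifts $Z_n$ satisfy the hypothesis of Lemma \ref{flat}, and write $Z^*Z=\sum_i a_i\otimes b_i$. Fix $\varepsilon>0$.

Apply Lemma \ref{flat} in $\B(L^2(\M_n))$. We obtain $c$-flat operators $\xi_n$, of finite ranks $r_n$ and with $c$ independent of $n$, such that
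\begin{equation}\label{almost}
\|Z_n\xi_n\|_2\ge(\|Z_n\|_{\min}-2\varepsilon)\|\xi_n\|_2.
\end{equation}
Let $m_n$ be least with $d_{m_n}\ge2r_n$, so that $d_{m_n}\le16r_n$. Choose a subspace $\K_n$ of dimension $d_{m_n}$ containing the ranges of $\xi_n$ and $\xi_n^*$. We view $\xi_n$ as an element of $\B(\K_n)=M_{d_{m_n}}$.

Apply Lemma \ref{excise} to $\K_n$, with tolerance $\delta_n$ and with the finite set consisting of $I$ and all $a_{i,n}$ and $b_{i,n}$. This gives $\theta_n$, $j_n$ and $v_n$. The $v_n$ are bounded along $\omega$, since $v_n^*v_n$ is within $\delta_n$ of a projection. Let $\bD$, $e$ and $\sigma$ be as in Lemma \ref{matrix}, and put
\[
v=(v_n),\qquad h=(j_n(\xi_n))\in\bD,\qquad X=vh\otimes v^*\in\bM\odot\bM^\op.
\]
By construction $v^*v=e$, and the elements $v^*a_iv=(j_n\theta_n(a_{i,n}))$ and $v^*b_iv=(j_n\theta_n(b_{i,n}))$ belong to $\bD$. Moreover,
\[
X^*X=h^*h\otimes e,\qquad X^*Z^*ZX=\sum\nolimits_i h^*(v^*a_iv)h\otimes v^*b_iv.
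\]
So Lemma \ref{matrix}(ii) yields, in $\C_\std(\bM)$,
\begin{equation}\label{scalars}
P_\sigma X^*XP_\sigma=\mu P_\sigma,\qquad P_\sigma X^*Z^*ZXP_\sigma=\lambda P_\sigma,
\end{equation}
where
\begin{align*}
\mu&=\lim_\omega\frac{\|\xi_n\|_2^2}{d_{m_n}}\ge\frac{c^2}{16}>0,\\
\lambda&=\lim_\omega\frac1{d_{m_n}}\sum\nolimits_i\Tr\big(\xi_n^*\theta_n(a_{i,n})\xi_n\theta_n(b_{i,n})\big)=\lim_\omega\frac{\|Z_n\xi_n\|_2^2}{d_{m_n}}.
\end{align*}
By \eqref{almost}, $(\lambda/\mu)^{1/2}\ge|Z|_{\min}-2\varepsilon$.

Now we pass to $\bN$. By Proposition \ref{std}, the identities \eqref{scalars} hold in $\C_\std(\bN)$ for $\Phi(X)$, $\Phi(Z)$ and $P_{\Phi\circ\sigma}$. They therefore hold in the quotient $\C_{\min}(\bN)$. The representation $\Phi\circ\sigma$ is anchored by Lemma \ref{matrix}(i). So Proposition \ref{anchor} gives a unit vector $\eta$ in the range of $P_{\Phi\circ\sigma}$, in the Hilbert--Schmidt ultraproduct of $\bN$. For this vector,
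\[
\|\Phi(X)\eta\|^2=\mu\quad\text{and}\quad\|\Phi(Z)\Phi(X)\eta\|^2=\lambda.
\]
Thus $|\Phi(Z)|_{\min}\ge|Z|_{\min}-2\varepsilon$, and $\varepsilon$ was arbitrary.
\end{proof}

The main result is now within reach.

\begin{theorem}\label{main}
For a factor $\M$ with separable predual, the following statements are equivalent:
\begin{enumerate}[label={\rm(\roman*)}]
\item $\M\cong\R$.
\item $\ell^\infty(\M)/c_0(\M)\cong\ell^\infty(\R)/c_0(\R)$.
\item A norm ultrapower of $\M$ is isomorphic to a norm ultrapower of $\R$.
\item $\M$ and $\R$ are elementarily equivalent as $C^*$-algebras.
\end{enumerate}
For an arbitrary factor $\M$, each of {\rm(ii)--(iv)} implies that $\M$ is injective and of type ${\rm II}_1$.
\end{theorem}

\begin{proof}
Statement (i) implies the others, and (ii)$\Rightarrow$(iii) is Lemma \ref{corona}. The implication (iv)$\Rightarrow$(iii) is the Keisler--Shelah theorem \cite[Theorem 5.7]{BBHU}; a further ultrapower makes the ultrafilter countably incomplete.

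Assume (iii), with isomorphism $\Phi$, and let $\M$ be any factor. Its ultrapower is finite and infinite-dimensional, so $\M$ is of type ${\rm II}_1$. View $Z\in\M\odot\M^\op$ as a constant family. The standard and minimal norms agree on $\R\odot\R^\op$. So Proposition \ref{std} and Theorem \ref{min} give
\[
\|Z\|_\std=|\Phi(Z)|_\std=|\Phi(Z)|_{\min}=\|Z\|_{\min}.
\]
By \ref{A}, $\M$ is injective, and it is isomorphic to $\R$ if its predual is separable.
\end{proof}

\section{Weak exactness}

In this section we show that norm ultrapowers also distinguish among non-injective factors. Recall Kirchberg's definition \cite[Chapter 14]{BO}. A von Neumann algebra $\M$ is \emph{weakly exact} if the following holds for each unital $C^*$-algebra $B$ and closed ideal $J\subseteq B$: every representation of $\M\otimes_{\min}B$ that is normal on $\M$ and vanishes on $\M\otimes J$ induces a representation of $\M\odot(B/J)$ that is continuous for the minimal norm.

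Below, tensor norms are minimal ones unless stated otherwise. For tuples $a\in\M^k$ and $b\in B^k$, we write $a\otimes b=\sum_i a_i\otimes b_i$. We always normalize so that $\sum_i\|a_i\|\le1$ and $\|b_i\|\le1$. Define
\[
w(a,b)=\sup\nolimits_\varphi\Re\varphi(a\otimes b),
\]
where $\varphi$ runs over the states of $\M\otimes_{\min}B$ whose restriction to $\M$ is $\tau$. When $b$ is a tuple in $\M$, we take $B=\M^\op$.

Two lemmas are prepared for Theorem \ref{exact}.

\begin{lemma}\label{w}
\begin{enumerate}[label={\rm(\roman*)}]
\item The number $w(a,b)$ is the supremum of $\Re\sum_i\tau(a_i\,\beta\alpha(b_i))$ over all $l$ and all u.c.p.\ maps $\alpha:B\to M_l$ and $\beta:M_l\to\M^\op$.
\item For $a,b\in\bM^k$, the number $\lim_\omega w(a_n,b_n)$ is preserved by every $*$-isomorphism $\bM\to\bN$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i). Each pair $\alpha,\beta$ defines a state $x\otimes y\mapsto\tau(x\,\beta\alpha(y))$ of the required kind. Conversely, given $\varphi$, compress its GNS representation to the copy of $L^2(\M)$ generated by the cyclic vector. The compression has the form $x\otimes y\mapsto x\otimes\psi(y)$ for a u.c.p.\ map $\psi:B\to\M^\op$. Now apply \ref{D}.

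(ii). For tuples in a type ${\rm II}_1$ factor $\M$ and $C>0$, let
\[
w_C(a,b)=\inf_{h=h^*,\ \|h\|\le C}\Big(\max\operatorname{sp}\big(\Re(a\otimes b)+h\otimes I\big)-\tau(h)\Big),
\]
where $h\in\M$ and the spectrum is taken in $\M\otimes_{\min}\M^\op$. The limit of $w_C(a_n,b_n)$ is given by the same formula with $h\in\bM$ and the spectrum taken in $\C_{\min}(\bM)$. It is therefore preserved, by Theorem \ref{min} and Lemma \ref{trace}. So it suffices to prove that $w\le w_C\le w+4/C$.

By the minimax theorem,
\[
w_C(a,b)=\max\nolimits_\varphi\big(\Re\varphi(a\otimes b)-C\|\varphi|_\M-\tau\|\big),
\]
the maximum being over all states. In particular $w\le w_C$.

Let $\varphi$ be a state and put $\delta=\|\varphi|_\M-\tau\|$. Split its GNS vector $\xi$ into its normal and singular parts $\xi_0$ and $\xi_1$ for the action of $\M$. If $h\in L^1(\M)$ is the density of the functional defined by $\xi_0$ on $\M$, then $\delta=\|h-I\|_1+\|\xi_1\|^2$. Add the representation on $S_2(L^2(\M))$ to the GNS representation. The map $xh^{1/2}\mapsto x\xi_0$ then extends to an $\M$-linear isometry $U$ from $L^2(\M)$ into the enlarged space. The vector state $\varphi'$ of $U(I)$ restricts to $\tau$, and by the Powers--St{\o}rmer inequality
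\[
\|U(I)-\xi\|\le\|I-h^{1/2}\|_2+\|\xi_1\|\le2\sqrt\delta.
\]
Thus $\|\varphi-\varphi'\|\le4\sqrt\delta$. Since $4\sqrt\delta-C\delta\le4/C$, we get $w_C\le w+4/C$.
\end{proof}

\begin{lemma}\label{crit}
Given $k$ and $\varepsilon>0$, there is a constant $K$ with the following property. Let $\M$ be a weakly exact type ${\rm II}_1$ factor and $a\in\M^k$. Then there is a unital subfactor $\D\cong M_{d_m}$, for some $m$, such that for every $b\in\M^k$ there are a u.c.p.\ map $\theta:\M\to\D$ and a state $\chi$ on $\M\otimes_{\min}\M^\op$ satisfying
\begin{enumerate}[label={\rm(\roman*)}]
\item $\chi(x\otimes I)\le K\tau(x)$ for all $x\ge0$;
\item $\chi(Y^*Y)^{1/2}\ge w(a,b)-3\varepsilon$, where $Y=\theta(a)\otimes b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s_l(b)$ be the supremum of $\|\theta(a)\otimes b\|$ over all u.c.p.\ maps $\theta:\M\to M_l$. It increases with $l$. We claim that, for some $l$,
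\begin{equation}\label{level}
w(a,b)\le s_l(b)+\varepsilon\qquad\text{for all }b\in\M^k.
\end{equation}
Otherwise, choose tuples $b^{(l)}$ and states $\varphi_l$ restricting to $\tau$ with $\Re\varphi_l(a\otimes b^{(l)})>s_l(b^{(l)})+\varepsilon$. Let $B=\ell^\infty(\M^\op)$, and let $J$ consist of the sequences tending to zero along a free ultrafilter. The limit $\varphi$ of the $\varphi_l$ is a state on $\M\otimes_{\min}B$ that restricts to $\tau$ and vanishes on $\M\otimes J$. Its GNS representation is normal on $\M$. If $\dot b$ denotes the image of $(b^{(l)})_l$ in $(B/J)^k$, weak exactness gives
\[
\lim_l s_l(b^{(l)})+\varepsilon\le\|a\otimes\dot b\|=\sup_\theta\lim_l\|\theta(a)\otimes b^{(l)}\|\le\lim_l s_l(b^{(l)}),
\]
where $\theta$ runs over all u.c.p.\ maps into matrix algebras. This contradiction proves \eqref{level}.

Choose $m$ with $d_m\ge l$, and any unital subfactor $\D\cong M_{d_m}$. Given $b$, take a u.c.p.\ map $\theta_0:\M\to M_l$ such that $Y_0=\theta_0(a)\otimes b$ has norm greater than $w(a,b)-2\varepsilon$. Let $Y_0$ act on the Hilbert--Schmidt operators from $L^2(\M)$ to $\CC^l$. Lemma \ref{flat}, applied in $\B(\CC^l\oplus L^2(\M))$, gives such an operator $\xi$ that is $c(\varepsilon)$-flat, of rank $r$ say, and satisfies
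\[
\|Y_0\xi\|_2\ge(w(a,b)-3\varepsilon)\|\xi\|_2.
\]

The ranges of $\xi$ and $Y_0\xi$ span a subspace $\K\subseteq\CC^l$ of dimension at most $(k+1)r$. Let $p$ be least with $d_p\ge\dim\K$. Then $p\le m$ and $d_p\le8(k+1)r$. Compress $\theta_0$ to $\K$ and add copies of $\tau$ to obtain a u.c.p.\ map $\theta:\M\to M_{d_p}$. We still have $(\theta(a)\otimes b)\xi=Y_0\xi$. The vector state of $\xi/\|\xi\|_2$ on $M_{d_p}\otimes\M^\op$ has restriction to $M_{d_p}$ bounded by $K$ times the normalized trace, where $K=8(k+1)c(\varepsilon)^{-2}$.

Finally, embed $M_{d_p}$ unitally in $\D$. Define $\chi$ by composing this vector state with $E\otimes\mathrm{id}$, where $E$ is the trace-preserving conditional expectation from $\M$ onto $M_{d_p}$.
\end{proof}

\begin{theorem}\label{exact}
Let $\M$ and $\N$ be type ${\rm II}_1$ factors with isomorphic norm ultrapowers. If $\M$ is weakly exact, then so is $\N$.
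\end{theorem}

\begin{proof}
Let $\Phi:\bN\to\bM$ be an isomorphism of norm ultrapowers. We index the coordinates of $\bN$ by $n$ and those of $\bM$ by $\nu$.

A sufficiently large multiple of a normal representation of $\N$ is a direct sum of copies of $L^2(\N)$. So it suffices to consider a state $\varphi$ on $\N\otimes_{\min}B$ that restricts to $\tau$ and vanishes on $\N\otimes J$, and to prove that
\begin{equation}\label{goal}
\Re\varphi(a\otimes b)\le\|a\otimes\dot b\|,\qquad a\in\N^k,\ b\in B^k,
\end{equation}
where $\dot b$ is the image of $b$ modulo $J$. Fix $\varepsilon>0$ and write $\Phi(a)=(x_\nu)$. Lemma \ref{crit}, applied to each $x_\nu$, gives subfactors $\D_\nu$. Let $\bD$ and $\sigma$ be associated with them as in Lemma \ref{matrix}, and put $\sigma'=\Phi^{-1}\circ\sigma$.

\medskip
\noindent\textbf{Claim.} \emph{There are u.c.p.\ maps $\alpha_n:\N\to M_{l_n}$ and $\beta_n:M_{l_n}\to\N$ such that $\lim_n\|\beta_n\alpha_n(y_n)-y_n\|_2=0$ for every $y\in\Phi^{-1}(\bD)$.}
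\medskip

Let $S$ be a finite generating set of $G$. For the tuples $(\sigma(s)/|S|)_{s\in S}$ and $(\sigma(s)^*)_{s\in S}$, the value of $w$ is $1$ in each coordinate; use the conditional expectation onto $\D_\nu$ in Lemma \ref{w}(i). By both parts of Lemma \ref{w}, there are maps $\alpha_n,\beta_n$ such that the state
\[
\varphi_0(x\otimes y)=\lim\nolimits_n\tau(x_n\,\beta_n\alpha_n(y_n))
\]
takes the value $1$ at each $\sigma'(s)\otimes\sigma'(s)^*$. Here we have used $M_l^\op\cong M_l$. The state $\varphi_0$ is defined on $\C_{\min}(\bN)$, hence on $\C_\std(\bN)$, and its GNS vector is fixed by $P_{\sigma'}$. For a unitary $y\in\Phi^{-1}(\bD)$, Lemma \ref{matrix}(ii) and Proposition \ref{std} give $(y^*\otimes y)P_{\sigma'}=P_{\sigma'}$. So $\varphi_0(y^*\otimes y)=1$. This proves the claim for unitaries, and the general case follows by linearity.

\medskip
Next we replace $b$ by tuples in $\N$. Fix $n$. By compactness, an approximate unit of $J$ contains a positive contraction $u$ such that $b'=(b_i(1-u))_i$ satisfies $\|t\otimes b'\|\le\|t\otimes\dot b\|+\varepsilon$ for all normalized $t\in M_{l_n}^k$. Also $\varphi(a\otimes b')=\varphi(a\otimes b)$. Choose maps $\alpha,\beta$ as in Lemma \ref{w}(i) that attain $w(a,b')$ within $\varepsilon$, and embed the matrix algebra containing $\alpha(b')$ unitally in $\N^\op$. The image $c_n\in\N^k$ of $\alpha(b')$ satisfies
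\begin{gather}
w(a,c_n)\ge\Re\varphi(a\otimes b)-\varepsilon,\label{c1}\\
\|t\otimes c_n\|\le\|t\otimes\dot b\|+\varepsilon\quad\text{for all normalized }t\in M_{l_n}^k.\label{c2}
\end{gather}

Put $c=(c_n)$. Apply Lemma \ref{crit} to the coordinates of $\Phi(c)$, obtaining maps $\theta_\nu$ and states $\chi_\nu$. Let $y\in\bN^k$ be given by $\Phi(y)=(\theta_\nu(x_\nu))$. By Theorem \ref{min}, the limit of the $\chi_\nu$ pulls back to a state $\chi$ on $\C_{\min}(\bN)$. By Lemma \ref{trace}, the restriction of $\chi$ to $\bN$ is bounded by $K$ times the trace. By \eqref{c1} and Lemma \ref{w}(ii),
\[
\chi\big((y\otimes c)^*(y\otimes c)\big)^{1/2}\ge\Re\varphi(a\otimes b)-4\varepsilon.
\]
The claim shows that the left side is unchanged when $y$ is replaced by $(\beta_n\alpha_n(y_n))$. Hence, using \eqref{c2},
\begin{equation}\label{nearly}
\Re\varphi(a\otimes b)-4\varepsilon\le\lim\nolimits_n\|\alpha_n(y_n)\otimes c_n\|\le\lim\nolimits_n\|y_n\otimes\dot b\|+\varepsilon.
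\end{equation}

It remains to compare $y$ with $a$. Since the $\theta_\nu$ are completely contractive, Theorem \ref{min} gives $|y\otimes z|_{\min}\le|a\otimes z|_{\min}$ for every $z\in\bN^k$. Choose u.c.p.\ maps $\gamma_n$ from $B/J$ into matrix subalgebras of $\N^\op$ with $\|y_n\otimes\gamma_n(\dot b)\|\ge\|y_n\otimes\dot b\|-\delta_n$. Taking $z=(\gamma_n(\dot b))$, we obtain
\[
\lim\nolimits_n\|y_n\otimes\dot b\|\le\|a\otimes\dot b\|.
\]
Together with \eqref{nearly}, this proves \eqref{goal}.
\end{proof}

By Lemma \ref{trace}, isomorphic norm ultrapowers have isomorphic tracial quotients. The converse fails for a large class of factors, which includes $L(\Lambda)$ for every exact i.c.c.\ group $\Lambda$.

\begin{corollary}\label{finer}
Let $\M$ be a weakly exact type ${\rm II}_1$ factor. There is a type ${\rm II}_1$ factor $\N$ with separable predual that has the same tracial first-order theory as $\M$, but no norm ultrapower isomorphic to one of $\M$.
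\end{corollary}

\begin{proof}
Osajda \cite{Osa} constructed a countable residually finite group $\Lambda$ that is not exact. Then $L(\Lambda)$ embeds in the tracial ultrapower of $\R$, hence in that of $\M$. Let $\N$ be a tracially elementary subfactor of the latter that contains $L(\Lambda)$ and has separable predual. The algebra $L(\Lambda)$ is not weakly exact \cite{Oz07}, and weak exactness passes to von Neumann subalgebras of type ${\rm II}_1$ factors \cite[Chapter 14]{BO}. So $\N$ is not weakly exact, and Theorem \ref{exact} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AAP} C. Akemann, J. Anderson and G. Pedersen, \emph{Excising states of $C^*$-algebras}, Canad. J. Math. \textbf{38} (1986), 1239--1260.

\bibitem{AW} C. Akemann and M. Walter, \emph{Unbounded negative definite functions}, Canad. J. Math. \textbf{33} (1981), 862--871.

\bibitem{AG} H. Ando and I. Goldbring, \emph{Fullness of ${\rm II}_1$ factors is preserved under ultraproducts}, arXiv:2612.22393.

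\bibitem{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's Property (T)}, Cambridge University Press, 2008.

\bibitem{BBHU} I. Ben Yaacov, A. Berenstein, C. W. Henson and A. Usvyatsov, \emph{Model theory for metric structures}, London Math. Soc. Lecture Note Ser. \textbf{350} (2008), 315--427.

\bibitem{BO} N. Brown and N. Ozawa, \emph{$C^*$-Algebras and Finite-Dimensional Approximations}, Grad. Stud. Math. \textbf{88}, Amer. Math. Soc., 2008.

\bibitem{Con} A. Connes, \emph{Classification of injective factors}, Ann. of Math. \textbf{104} (1976), 73--115.

\bibitem{Bic} \emph{A counterexample to the ultrapower bicommutant conjecture}, arXiv:2612.18868.

\bibitem{EL} E. Effros and E. C. Lance, \emph{Tensor products of operator algebras}, Adv. Math. \textbf{25} (1977), 1--34.

\bibitem{FHS} I. Farah, B. Hart and D. Sherman, \emph{Model theory of operator algebras III: elementary equivalence and ${\rm II}_1$ factors}, Bull. Lond. Math. Soc. \textbf{46} (2014), 609--628.

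\bibitem{GJKP} I. Goldbring, D. Jekel, S. Kunnawalkam Elayavalli and J. Pi, \emph{Uniformly super McDuff ${\rm II}_1$ factors}, arXiv:2303.02809.

\bibitem{HMS} D. Hadwin, M. Ma and J. Shen, \emph{Voiculescu's theorem in properly infinite factors}, arXiv:2403.05799.

\bibitem{Hal} P. Halmos, \emph{Ten problems in Hilbert space}, Bull. Amer. Math. Soc. \textbf{76} (1970), 887--933.

\bibitem{HW} S. Hua and S. White, \emph{Uniqueness for embeddings of nuclear $C^*$-algebras into type ${\rm II}_1$ factors}, arXiv:2601.08779.

\bibitem{Osa} D. Osajda, \emph{Residually finite non-exact groups}, Geom. Funct. Anal. \textbf{28} (2018), 509--517.

\bibitem{Oz07} N. Ozawa, \emph{Weakly exact von Neumann algebras}, J. Math. Soc. Japan \textbf{59} (2007), 985--991.

\bibitem{Oz26} N. Ozawa, \emph{The hyperfinite ${\rm II}_1$ factor is not quasidiagonal}, arXiv:2609.08892.

\bibitem{Pet} J. Peterson, \emph{On ultraproduct approximations and property (T) factors}, arXiv:2605.16669.

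\bibitem{SS} J. Shen and R. Shi, \emph{Reducible operators in non-$\Gamma$ type ${\rm II}_1$ factors}, arXiv preprint, 2019.

\bibitem{Voi} D. Voiculescu, \emph{A non-commutative Weyl--von Neumann theorem}, Rev. Roumaine Math. Pures Appl. \textbf{21} (1976), 97--113.

\bibitem{Was} S. Wassermann, \emph{$C^*$-algebras associated with groups with Kazhdan's property T}, Ann. of Math. \textbf{134} (1991), 423--431.

\end{thebibliography}

\end{document}
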